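\documentclass[11pt,a4paper,reqno]{amsart}

\title{Tensor products of Demazure modules in good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\St}{\mathrm{St}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\V}{\mathbb{V}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
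\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
A tensor product of two Demazure modules need not be filtered by Demazure modules, and the weaker filtrations proposed by Polo and by van der Kallen need not exist either. We prove that a single twist repairs this in every good characteristic, and in every characteristic for $GL_n$: the tensor product of any two Demazure modules with the character $\rho$ is filtered by Demazure modules. The proof rests on a second result. We show that the logarithmic de Rham complex of a fiber product of any number of Bott--Samelson bundles over the flag variety decomposes equivariantly after tensoring with the Steinberg module. This yields Kodaira--Akizuki--Nakano vanishing and good filtrations on these varieties, with no bound on the dimension. As applications, we obtain a twisted form of key positivity and determine the modules whose tensor products preserve excellent filtrations.
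\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$. Throughout, $G$ is either $GL_n$, with $p$ arbitrary, or a simply connected simple group not of type A, with $p$ good. Thus we exclude $p=2$ in types B, C, D, $p=2,3$ in the exceptional types, and $p=5$ in type $E_8$. Let $B$ be a Borel subgroup, $W$ the Weyl group, and $k_\lambda$ the one-dimensional $B$-module of weight $\lambda$. For a dominant weight $\lambda$ and $w\in W$, let $V_w(\lambda)$ be the Demazure module, that is, the $B$-submodule of the Weyl module $V(\lambda)$ generated by a vector of weight $w\lambda$. A \emph{Demazure flag} of a $B$-module is a filtration whose successive quotients are Demazure modules.

In characteristic $0$, the module $V(\lambda)\otimes V(\mu)$ is a direct sum of Weyl modules. In positive characteristic it is still filtered by Weyl modules, by the theorem of Wang, Donkin and Mathieu (see \cite{M2}). One would like to have the same statement for Demazure modules. It is false in general (see \cite{vdK2}), but it holds when one factor is one-dimensional.

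\begin{thm}[Polo, Mathieu; \cite{Po,M1,M2}]\label{PM}
For dominant weights $\lambda,\mu$ and $w\in W$, the module $k_\lambda\otimes V_w(\mu)$ has a Demazure flag.
\end{thm}

Kouno \cite{Ko} settled the corresponding question for crystals. The product $\mathcal{B}_v(\lambda)\otimes\mathcal{B}_w(\mu)$ is a union of Demazure crystals exactly when the shortest element of $vW_\lambda$ is a product of left descents of the longest element of $wW_\mu$; see also \cite{ADG}. For arbitrary pairs of modules, Polo \cite{Po} and van der Kallen \cite[Section 6.3]{vdK2} asked for filtrations of two weaker kinds. Hodges \cite{Ho} has recently shown that even the weaker of these can fail to exist, for a reason already visible in the character.

Our first main result is a tensor product theorem for all pairs of Demazure modules. Fix a weight $\rho$ which takes the value $1$ on every simple coroot.

\begin{thm}\label{main1}
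For all dominant weights $\lambda,\mu$ and all $v,w\in W$, the module
\begin{align*}
k_\rho\otimes V_v(\lambda)\otimes V_w(\mu)
\end{align*}
has a Demazure flag.
\end{thm}

By restriction from $GL_n$, this also holds for $SL_n$ in every characteristic. We prove a stronger statement, Theorem \ref{tensor}, which involves van der Kallen's relative Schubert filtrations (Definition \ref{filt}). It leads to the following description of all modules which can take the place of $k_\lambda$ in Theorem \ref{PM}.

\begin{thm}\label{app1}
Let $M$ be a finite dimensional $B$-module. Then $M\otimes V_w(\mu)$ has a Demazure flag for all $w$ and $\mu$ if and only if $k_\rho\otimes M^*$ has a relative Schubert filtration.
\end{thm}

We deduce Theorem \ref{main1} from a vanishing theorem on the varieties
\begin{align*}
Y=G\times^B(Z_1\times\cdots\times Z_r),
\end{align*}
where $Z_1,\dots,Z_r$ are Bott--Samelson varieties; the case $r=3$ suffices. For $p=0$, the Kawamata--Viehweg theorem applies, much as in Brion's proof of positivity in $K$-theory \cite{Br}, and the deduction is short. The substance of this paper is the case $p>0$, where the usual tools are not available. Mathieu's Frobenius splitting method handles two factors $Z_a$ but not three. The theorem of Deligne and Illusie \cite{DI} requires $p\geq\dim Y$. Beyond that range, liftability does not force the de Rham complex to decompose \cite{Pe1}. Kodaira vanishing can fail even on a projective bundle over a flag variety \cite{LR}. Moreover, we need the vanishing of the cohomology of $G$ in addition to that of sheaves.

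Our second main result supplies what is missing. Let $E\subset Y$ be the normal crossing divisor formed by the boundaries of the $Z_a$. Let $F:Y\to Y'$ be the relative Frobenius morphism and $\St$ the Steinberg module.

\begin{thm}\label{main2}
Assume that $p>0$.
\begin{enumerate}
\item In the $G$-equivariant derived category of $Y'$, we have
\begin{align*}
\St\otimes F_*\Omega^\bullet_Y(\log E)\simeq\bigoplus_j\St\otimes\Omega^j_{Y'}(\log E')[-j].
\end{align*}
\item Let $\cM$ be a $G$-linearized line bundle and $\Delta$ a $\mathbb{Q}$-divisor supported on $E$ such that $\cM(\Delta)$ is ample. Then
\begin{align*}
H^i\bigl(Y,\Omega^j_Y(\log E)\otimes\cM(\lfloor\Delta\rfloor)\bigr)=0\qquad(i+j>\dim Y),
\end{align*}
and $H^0(Y,\omega_Y\otimes\cM(E+\lfloor\Delta\rfloor))$ has a good filtration.
\end{enumerate}
\end{thm}

Petrov \cite{Pe2} proved that the de Rham complex of a smooth Frobenius split variety decomposes, using the fact that it always decomposes after pullback by Frobenius. We do not have a Frobenius splitting of $Y$. Our idea is to split instead the Frobenius map from $\cO_{Y'}$ to the divided power envelope of $Y$ in $\prod_aG\times^BZ_a$. Mathieu's canonical splittings reduce this to the small diagonal of $(G/B)^r$. There it follows from a rigidity property of tensor powers of the Steinberg module, Lemma \ref{rigid}. The double complex of Section \ref{PD} is modeled on one of Ogus and Vologodsky \cite{OV}. The use of the Steinberg block was suggested by the splitting of differential operators in \cite{BMR}. The passage from (1) to (2) is an equivariant form of the arguments of Raynaud (see \cite{DI}) and Hara \cite{Ha}.

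We do not know whether Theorem \ref{main1} holds in bad characteristic. The hypothesis on $p$ enters only through Theorem \ref{goodp}.

In Section \ref{groups}, we collect the facts about $G$-modules that we need. In Section \ref{Dem}, we review Demazure modules and Bott--Samelson varieties. Section \ref{PD} concerns divided power envelopes. We prove the two parts of Theorem \ref{main2} in Sections \ref{decomp} and \ref{vanishing}. In Section \ref{mainsec}, we give an example and prove Theorem \ref{main1}. Section \ref{application} contains the applications, including Theorem \ref{app1}.

\section{Reductive Groups and Their Representations}\label{groups}

Our general reference for this section is \cite{Ja}. Until the end of Section \ref{vanishing}, we assume that $p>0$.

\subsection{Good filtrations}
Write $B=TU$, where $T$ is a maximal torus and the roots of $U$ are positive. Let $\g$, $\mathfrak{b}$, $\mathfrak{n}$ be the Lie algebras of $G$, $B$, $U$. Let $w_\circ$ be the longest element of $W$, and put $\rho^*:=-w_\circ\rho$. The differences $\rho^*-\rho$ and $\sum_{\alpha>0}\alpha-2\rho$ are characters of $G$; they vanish unless $G=GL_n$.

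Put $X:=G/B$, with base point $o$, and $\cL(\lambda):=G\times^Bk_{-\lambda}$. For dominant $\lambda$, the module $H^0(\lambda):=H^0(X,\cL(\lambda))=V(\lambda)^*$ has lowest weight $-\lambda$, and $\cL(\lambda)$ has no higher cohomology. A \emph{good filtration} of a $G$-module is a filtration with successive quotients of the form $H^0(\lambda)$.

\begin{thm}[{\cite[II.4]{Ja}, \cite{M2}}]\label{good}
A finite dimensional $G$-module $M$ has a good filtration if and only if $H^i(G,M\otimes H^0(\lambda))=0$ for all dominant $\lambda$ and all $i>0$. The class of such modules is closed under tensor products. The module $k[G]$ is an increasing union of such modules.
\end{thm}

\begin{thm}\label{goodp}
The following hold under our hypothesis on $G$ and $p$.
\begin{enumerate}
\item \cite[4.4]{AJ}, \cite[II.4.22]{Ja} We have $\g\simeq\g^*$, and every $\Sym^m(\g^*)$ has a good filtration.
\item (Springer; see \cite[Section 9]{BR}) There is a $G$-equivariant isomorphism from the unipotent variety of $G$ onto the nilpotent variety of $\g$ which carries $U$ onto $\mathfrak{n}$.
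\end{enumerate}
\end{thm}

For a $G$-variety $Y$, we denote by $H^i_G(Y,-)$ the derived functors of $\Gamma(Y,-)^G$ on equivariant quasi-coherent sheaves. If $Y=G\times^BZ$, then
\begin{align}\label{recip}
H^i_G(Y,\cF)=H^i(B,R\Gamma(Z,\cF|_Z)).
\end{align}

\subsection{Frobenius morphisms and Steinberg modules}
For a variety $Y$, let $F:Y\to Y'$ be the relative Frobenius morphism. A prime denotes the Frobenius twist of a sheaf or a divisor, and $M^{(1)}$ denotes that of a module. As $F$ is a homeomorphism, we usually omit $F_*$. Let $G_1$ be the kernel of $G\to G'$. A $G_1$-module is the same as a module over the restricted enveloping algebra $u(\g)$. If $G$ acts on $Y$, then it acts on $Y'$ through $G'$. In particular $X'=G/G_1B$.

Put $\St:=H^0((p-1)\rho)$.

\begin{thm}[{\cite[II.3.18, II.3.19, II.10.2]{Ja}}]\label{St}
The module $\St$ is simple, projective and injective over $G_1$, and $\St^*\simeq H^0((p-1)\rho^*)$. The natural map $\St\otimes\cO_{X'}\to F_*\cL((p-1)\rho)$ is an isomorphism. Hence $\St\otimes H^0(\lambda)^{(1)}\simeq H^0(p\lambda+(p-1)\rho)$ for dominant $\lambda$.
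\end{thm}

It follows that $H^*(G_1,\End(\St))=k$. For a bounded complex $K$ of $G'$-equivariant quasi-coherent sheaves on $Y'$, the Hochschild--Serre spectral sequence therefore gives
\begin{align}\label{inflation}
H^i_{G'}(Y',K)\simeq H^i_G(Y',K\otimes\End(\St)).
\end{align}

\section{Demazure Modules and Bott--Samelson Varieties}\label{Dem}

For the material of this section, see \cite{BK} and \cite{vdK2}. Everything here except Lemma \ref{canonical} also holds for $p=0$.

\subsection{Excellent filtrations and relative Schubert filtrations}
For $w\in W$, let $X_w$ be the closure of $BwB/B$, and $\partial X_w:=X_w\setminus BwB/B$, with the reduced structure.

\begin{defn}\label{filt}
Let $\lambda$ be a dominant weight, with stabilizer $W_\lambda$.
\begin{enumerate}
\item We set $P_w(\lambda):=H^0(X_w,\cL(\lambda))=V_w(\lambda)^*$. An \emph{excellent filtration} of a $B$-module is a filtration with successive quotients of this form.
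\item If $w$ is the shortest element of $wW_\lambda$, let $Q_w(\lambda)\subset P_w(\lambda)$ be the submodule of sections vanishing on $\partial X_w$. A \emph{relative Schubert filtration} is a filtration with successive quotients of this form.
\end{enumerate}
\end{defn}

Thus $M$ has a Demazure flag if and only if $M^*$ has an excellent filtration. Both kinds of filtration are preserved by twisting with characters of $G$.

\begin{thm}[van der Kallen; {\cite{vdK1}, \cite[Chapters 2 and 3]{vdK2}}]\label{criterion}
Let $M$ be a finite dimensional $B$-module.
\begin{enumerate}
\item $M$ has an excellent filtration if and only if $H^i(B,M\otimes Q_w(\lambda))=0$ for all $Q_w(\lambda)$ and all $i>0$.
\item $M$ has a relative Schubert filtration if and only if $H^i(B,M\otimes P_w(\lambda))=0$ for all $P_w(\lambda)$ and all $i>0$.
\item If $M$ has an excellent filtration, then it has a relative Schubert filtration.
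\end{enumerate}
\end{thm}

\subsection{Bott--Samelson varieties}
Let $w=s_{i_1}\cdots s_{i_l}$ be a reduced expression, and $\theta:Z\to X_w$ the corresponding Bott--Samelson resolution. It is a smooth $B$-stable closed subvariety of $X^l$. The boundary $\partial Z=\partial_1Z+\cdots+\partial_lZ$ is a $B$-stable simple normal crossing divisor. It maps onto $\partial X_w$, and its complement is an affine space. In particular, the divisors $\partial_jZ$ generate $\operatorname{Pic}Z$. We have a $B$-equivariant isomorphism
\begin{align}\label{omega}
\omega_Z\simeq\cO(-\partial Z)\otimes\theta^*\cL(-\rho)\otimes k_{-\rho}.
\end{align}

Put $\beta_j:=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$, which is a positive root. By the Chevalley formula, $\theta^*\cL(\nu)$ has a rational section which is a $B$-eigenvector of weight $-w\nu$, with divisor $-\sum_j\langle w\nu,\beta_j^\vee\rangle\partial_jZ$. Taking $\nu=-w^{-1}\rho$, we obtain
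\begin{align}\label{Chev}
\cO\Bigl(\sum_j\langle\rho,\beta_j^\vee\rangle\,\partial_jZ\Bigr)\simeq\theta^*\cL(-w^{-1}\rho)\otimes k_{-\rho}.
\end{align}
All coefficients on the left are positive.

The resolution $\theta$ is rational \cite[Sections 3.3 and 3.4]{BK}. In view of (\ref{omega}), the derived direct images of $\cO_Z$ and $\cO(-\partial Z)$ are therefore $\cO_{X_w}$ and the ideal sheaf of $\partial X_w$. By Ramanathan's theorem on unions of Schubert varieties (see \cite[Appendix A]{vdK2}), these two sheaves have no higher cohomology after twisting by $\cL(\lambda)$ with $\lambda$ dominant. Hence, for $w$ shortest in $wW_\lambda$,
\begin{align}\label{sections}
R\Gamma(Z,\theta^*\cL(\lambda))=P_w(\lambda),\qquad R\Gamma(Z,\theta^*\cL(\lambda)(-\partial Z))=Q_w(\lambda).
\end{align}

Finally, $Z$ has a $B$-canonical Frobenius splitting in the sense of Mathieu. This means the following.

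\begin{lem}[{\cite{M2}, \cite[Section 4.1]{BK}}]\label{canonical}
There is a $B$-homomorphism $\St\otimes k_{(p-1)\rho}\to\Hom_{\cO_{Z'}}(\cO_Z,\cO_{Z'})$ which sends a lowest weight vector (of weight $0$) to a splitting of $\cO_{Z'}\to\cO_Z$.
\end{lem}

\section{Divided Power Envelopes}\label{PD}

For divided power (PD) envelopes, we refer to \cite{BO}. In this section, $\widetilde{Y}$ is any smooth $G$-variety with a $G$-stable simple normal crossing divisor $\widetilde{E}$. Let $Y\subset\widetilde{Y}$ be a smooth $G$-stable closed subvariety of dimension $d$ which is transversal to all intersections of components of $\widetilde{E}$. Put $E:=\widetilde{E}\cap Y$, and abbreviate
\begin{align*}
\Omega^j:=\Omega^j_Y(\log E),\qquad\Omega'^j:=\Omega^j_{Y'}(\log E').
\end{align*}
The de Rham complex $\Omega^\bullet$ is $\cO_{Y'}$-linear, and we have the Cartier isomorphism $C^{-1}:\Omega'^j\to\mathcal{H}^j(\Omega^\bullet)$; see \cite{DI}.

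Let $\cD$ be the PD envelope of $Y$ in $\widetilde{Y}$. The $p$-th power of a function vanishing on $Y$ is zero in $\cD$. Hence $\cD$ is an $\cO_{Y'}$-algebra through Frobenius. It is locally free over $\cO_{Y'}$.

\begin{prop}\label{formal}
In the derived category of $G$-equivariant quasi-coherent sheaves on $Y'$, there is an isomorphism
\begin{align*}
\bigoplus_j\cD\otimes_{\cO_{Y'}}\Omega'^j[-j]\simeq\cD\otimes_{\cO_{Y'}}\Omega^\bullet
\end{align*}
which induces $1\otimes C^{-1}$ on cohomology sheaves.
\end{prop}

\begin{proof}
Let $\Theta\to Y\times\widetilde{Y}$ be the logarithmic product. It classifies, for each component $H$ of $\widetilde{E}$, an isomorphism $\pr_2^*\cO(H)\to\pr_1^*(\cO(H)|_Y)$ matching the canonical sections. The identity isomorphisms give a diagonal embedding $Y\subset\Theta$. Let $\cP$ be its PD envelope. It is an $\cO_Y$-algebra through $\pr_1$ and a $\cD$-algebra through $\pr_2$, and the two resulting $\cO_{Y'}$-structures agree. Since $\Omega^1_{\Theta/\widetilde{Y}}=\pr_1^*\Omega^1$, differentiation relative to $\widetilde{Y}$ gives a $\cD$-linear integrable logarithmic connection $\nabla$ on $\cP$. Let $\psi:\cP\to\cP\otimes_{\cO_{Y'}}\Omega'^1$ be its $p$-curvature. All these objects are $G$-equivariant.

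We describe them locally. Choose functions $x_1,\dots,x_d$ on $\widetilde{Y}$ which restrict to \'etale coordinates on $Y$, with $\widetilde{E}=\{x_1\cdots x_l=0\}$. For $i\leq l$, there is a unit $u_i$ on $\Theta$ with $\pr_1^*x_i=u_i\pr_2^*x_i$. Set
\begin{align*}
(\xi_i,\tau_i):=\begin{cases}(u_i-1,\ dx_i/x_i)&(i\leq l),\\(\pr_1^*x_i-\pr_2^*x_i,\ dx_i)&(i>l).\end{cases}
\end{align*}
The map $(\pr_2,\xi):\Theta\to\widetilde{Y}\times\mathbb{A}^d$ is \'etale and identifies the diagonal with $Y\times\{0\}$. Hence $\cP$ is the PD polynomial algebra $\cD\langle\xi_1,\dots,\xi_d\rangle$. Write $\partial_i:=\partial/\partial\xi_i$. The $\tau_i$-component of $\nabla$ is $u_i\partial_i$ for $i\leq l$, and $\partial_i$ for $i>l$. Since $(u_i\partial_i)^p-u_i\partial_i=u_i^p\partial_i^p$ and $u_i^p=1$ in $\cP$, we have
\begin{align*}
\psi=\sum_{i=1}^d\partial_i^p\otimes\tau_i'.
\end{align*}

The operators $\partial_i^p$ are $\cO_Y$-linear, and they commute with each other and with $\nabla$. So $\nabla$ and $\psi$ make $\cP\otimes_{\cO_Y}\Omega^\bullet\otimes_{\cO_{Y'}}\Omega'^\bullet$ a double complex. Let $K$ be its total complex, with the Koszul sign rule. Locally, $K$ is the tensor product over $\cD$ of the analogous complexes in one variable. There are natural equivariant maps of complexes
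\begin{align*}
\bigoplus_j\cD\otimes_{\cO_{Y'}}\Omega'^j[-j]\longrightarrow K\longleftarrow\cD\otimes_{\cO_{Y'}}\Omega^\bullet.
\end{align*}
The operator $\partial_i$ on $\cD\langle\xi_i\rangle$ is surjective with kernel $\cD$, and the same is true of $u_i\partial_i$. Hence the first map is a quasi-isomorphism, and $\mathcal{H}^*(K)$ is free over $\cD$ on the products of the $\tau_i'$.

The cohomology of $\cD\otimes_{\cO_{Y'}}\Omega^\bullet$ is free over $\cD$ on the products of the classes $C^{-1}(\tau_i')$. These classes are represented by $\tau_i$ for $i\leq l$ and by $x_i^{p-1}\tau_i$ for $i>l$. It remains to see that these forms are cohomologous to $\tau_i'$ in $K$. As $(p-1)!=-1$ and $\xi_i^p=0$, we have
\begin{align*}
(\nabla+\psi)\bigl(\xi_i^{[p]}\bigr)=-\xi_i^{p-1}\tau_i+\tau_i'.
\end{align*}
If $i\leq l$, then $\xi_i^{p-1}=1+u_i+\cdots+u_i^{p-1}$, and $u_i^a\tau_i=(\nabla+\psi)(u_i^a/a)$ for $0<a<p$. If $i>l$, then $\pr_1^*x_i^{p-1}-\xi_i^{p-1}$ is a polynomial in $\xi_i$ over $\cD$ of degree less than $p-1$, so its product with $\tau_i$ is a coboundary. This proves the assertion in both cases.
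\end{proof}

\section{Decomposition of the de Rham Complex}\label{decomp}

Fix Bott--Samelson varieties $Z_1,\dots,Z_r$. From now on, we set
\begin{align*}
Y_a:=G\times^BZ_a,\qquad\widetilde{Y}:=Y_1\times\cdots\times Y_r,\qquad Y:=Y_1\times_X\cdots\times_XY_r.
\end{align*}
Thus $Y$ is the inverse image of the small diagonal $X\subset X^r$ under the smooth map $\widetilde{Y}\to X^r$. Let $\widetilde{E}$ be the sum of the pullbacks of the divisors $G\times^B\partial Z_a$. It has relative normal crossings over $X^r$, so we are in the setting of Section \ref{PD}. We write $E=E_1+\cdots+E_r$, where $E_a$ comes from $\partial Z_a$. The goal of this section is the following splitting.

\begin{thm}\label{split}
There is a $G$-equivariant $\cO_{Y'}$-linear map $\cD\to\End(\St)\otimes\cO_{Y'}$ which sends $1$ to $\id\otimes1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main2}(1), assuming Theorem \ref{split}]
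Letting $\End(\St)$ act on $\St$, we get an equivariant retraction of $\St\otimes\cO_{Y'}\to\St\otimes\cD$. Together with Proposition \ref{formal}, it gives morphisms
\begin{align*}
\bigoplus_j\St\otimes\Omega'^j[-j]\to\bigoplus_j\St\otimes\cD\otimes\Omega'^j[-j]\simeq\St\otimes\cD\otimes\Omega^\bullet\to\St\otimes\Omega^\bullet.
\end{align*}
The composite induces $1\otimes C^{-1}$ on cohomology sheaves, so it is an isomorphism.
\end{proof}

\subsection{Rigidity of tensor powers of the Steinberg module}
Put $\V:=\St^{\otimes r}$. It is a simple projective $u(\g^r)$-module, so $\End(\V)$ is a block of $u(\g^r)$. We also regard $\V$ as a module over the diagonal copies of $G$ and $\g$.

The elements $x^p-x^{[p]}$, $x\in\g^r$, generate a central subalgebra $\mathcal{Z}\simeq\Sym(\g^r)^{(1)}$ of $U(\g^r)$, over which $U(\g^r)$ is free of finite rank. Let $\m\subset\mathcal{Z}$ be the ideal generated by all these elements. Let $\mathfrak{d}\subset\m$ be the ideal generated by those with $x$ in the diagonal $\g$. For $m\geq1$, set
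\begin{align*}
R_m:=\mathcal{Z}/(\mathfrak{d}+\m^m),\qquad U_m:=U(\g^r)\otimes_{\mathcal{Z}}R_m.
\end{align*}
Lift the central idempotent of the block $\End(\V)$ of $U_1=u(\g^r)$ to an idempotent $\varepsilon\in U_m$. By Nakayama's lemma, $\varepsilon U_m(1-\varepsilon)=(1-\varepsilon)U_m\varepsilon=0$. So $\varepsilon$ is central. It is therefore unique and $G$-invariant. The algebras $A_m:=\varepsilon U_m$ form an inverse system of $G$-algebras with $A_1=\End(\V)$, and $A_m$ is free over $R_m$. Since $\mathfrak{d}$ vanishes in $A_m$, the diagonal embedding of $\g$ induces $G$-equivariant algebra homomorphisms
\begin{align*}
\delta_m:u(\g)\to A_m.
\end{align*}

\begin{lem}\label{rigid}
There is a compatible system of $G$-equivariant algebra homomorphisms $\sigma_m:\End(\V)\to A_m$ such that $\sigma_1=\id$ and $\sigma_m\delta_1=\delta_m$.
\end{lem}

\begin{proof}
Suppose that $\sigma_m$ has been constructed. Put $N:=\Sym^m(\g^r/\g)$. As $\g^r/\g\simeq\g^{r-1}$, the module $N$ has a good filtration, by Theorems \ref{good} and \ref{goodp}(1). The kernel $J$ of $A_{m+1}\to A_m$ has square zero, and
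\begin{align*}
J\simeq\End(\V)\otimes N^{(1)}
\end{align*}
as a $G$-module and as an $\End(\V)$-bimodule. Let $\mathcal{S}$ be the set of all algebra homomorphisms $\sigma:\End(\V)\to A_{m+1}$ which lift $\sigma_m$ and satisfy $\sigma\delta_1=\delta_{m+1}$. We must find a $G$-fixed point of $\mathcal{S}$.

A matrix algebra has no higher Hochschild cohomology. So $\sigma_m$ lifts to an algebra homomorphism $\sigma$, and the other lifts are the maps $\sigma+[j,-]$ with $j\in J$. The difference $\delta_{m+1}-\sigma\delta_1$ is a derivation $u(\g)\to J$. It is inner, because $\Ext^1_{u(\g)}(\V,\V)=0$. Hence $\mathcal{S}$ is not empty. It is a $G$-stable affine subspace of $\Hom_k(\End(\V),A_{m+1})$ whose space of translations is
\begin{align*}
(C/k)\otimes N^{(1)},\qquad\text{where }C:=\End_{G_1}(\V).
\end{align*}

An element $x\in\g$ acts on $\End(\V)$ and on $A_{m+1}$ as the commutator with $\delta_1(x)$ and with $\delta_{m+1}(x)$, respectively. Therefore every element of $\mathcal{S}$ is $G_1$-invariant. The obstruction to a $G$-fixed point thus lies in the middle term of the exact sequence
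\begin{align*}
H^1(G',C\otimes N^{(1)})\to H^1(G',(C/k)\otimes N^{(1)})\to H^2(G',N^{(1)}).
\end{align*}
The last term is a twist of $H^2(G,N)=0$. The first term embeds by inflation in $H^1(G,\End(\V)\otimes N^{(1)})$. This group vanishes too, since
\begin{align*}
\End(\V)\otimes N^{(1)}=(\St\otimes N^{(1)})\otimes\St^{\otimes(r-1)}\otimes(\St^*)^{\otimes r}
\end{align*}
has a good filtration, by Theorems \ref{good} and \ref{St}.
\end{proof}

\subsection{The small diagonal}
Let $\cD_X$ be the PD envelope of the small diagonal in $X^r$. Let $\cL$ be the line bundle $\cL((p-1)\rho)^{\boxtimes r}$ on $X^r$, so that $H^0(X^r,\cL)=\V$.

\begin{prop}\label{diagonal}
The natural map $\V\otimes\cO_{X'}\to\cD_X\otimes_{\cO_{X^r}}\cL$ has a $G$-equivariant $\cO_{X'}$-linear retraction.
\end{prop}

\begin{proof}
Let $\Phi$ be the fiber of the $\cO_{X'}$-module $\cD_X\otimes\cL$ at the base point of $X'=G/G_1B$. It is enough to construct a retraction of $\V\to\Phi$ which commutes with $B$ and with $\g$.

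We first make $\g^r$ act on $\Phi$. Choose coordinates $z_\alpha$ on the big cell around $o$, where $z_\alpha$ has weight $\alpha$ and $\alpha$ runs over the positive roots. Let $z_{a,\alpha}$ be the corresponding coordinates on the $a$-th factor of $X^r$. Trivialize $\cL$ on the product of the big cells by a lowest weight vector of $\V$. Let $\Psi$ be the tensor product of $\cL$ with the PD envelope of the point $(o,\dots,o)$ in $X^r$, so that $\Psi\simeq k\langle z_{a,\alpha}\rangle$.

An element $x\in\g^r$ acts on $\cL$, and hence on $\Psi$, by an operator $\sum f_{a,\alpha}\partial_{a,\alpha}+f$. In the Weyl algebra, we have
\begin{align*}
x^p-x^{[p]}=\sum f_{a,\alpha}^p\partial_{a,\alpha}^p,
\end{align*}
because the difference has order less than $p$ and annihilates all local sections of $\cL$. On $\Psi$, the function $f_{a,\alpha}^p$ acts by its value at $(o,\dots,o)$. So the generators of $\m$ act on $\Psi$ by the linear combinations of the operators $\partial_{a,\alpha}^p$, and the generators of $\mathfrak{d}$ act by the linear combinations of the operators $\sum_a\partial_{a,\alpha}^p$. In particular, each element of $\Psi$ is annihilated by a power of $\m$. The annihilator of $\m$ is $k[z_{a,\alpha}]/(z_{a,\alpha}^p)$, which is $\V$ by Theorem \ref{St}.

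Now use the coordinates $z_{1,\alpha}$ and $z_{a,\alpha}-z_{1,\alpha}$ for $a\geq2$. In these coordinates,
\begin{align*}
\Phi=\bigl(k[z_{1,\alpha}]/(z_{1,\alpha}^p)\bigr)\langle z_{a,\alpha}-z_{1,\alpha}\mid a\geq2\rangle,
\end{align*}
and $\sum_a\partial_{a,\alpha}^p$ becomes the $p$-th partial derivative with respect to $z_{1,\alpha}$. Thus the natural map $\Phi\to\Psi$, which commutes with $B$ and $\g$, identifies $\Phi$ with the annihilator of $\mathfrak{d}$. In this way $\Phi$ is a $U(\g^r)$-module.

Let $\Phi_m\subset\Phi$ be the annihilator of $\m^m$. The quotient $\Phi_m/\Phi_{m-1}$ embeds in a direct sum of copies of $\Phi_1=\V$. Hence $\Phi_m$ is an $A_m$-module. By Lemma \ref{rigid}, we obtain a $B$-equivariant action of $\End(\V)$ on $\Phi$. It extends the action on $\V$, and the diagonal $\g$ acts on $\Phi$ through $\delta_1$. Consequently,
\begin{align*}
\Phi\simeq\V\otimes H,\qquad H:=\Hom_{\End(\V)}(\V,\Phi),
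\end{align*}
where $B$ acts on both factors and $\g$ acts only on the first.

The coordinates show that $\Phi$ has the same lowest weight as $\V$, with multiplicity one, and that its other weights are obtained from it by adding positive roots. Therefore the weight space $H_0$ is spanned by the inclusion $\V\to\Phi$, and the other weights of $H$ are nonzero sums of positive roots. So the projection $H\to H_0$ is $B$-equivariant. Its tensor product with $\V$ is the desired retraction.
\end{proof}

\subsection{Proof of Theorem \ref{split}}
By Lemma \ref{canonical}, there is a $B$-equivariant $\cO_{Z_a'}$-linear map
\begin{align*}
\cO_{Z_a}\to\cO_{Z_a'}\otimes k_{-(p-1)\rho}\otimes\St^*.
\end{align*}
Since $Z_a$ is projective, the image of $1$ is a vector of $k_{-(p-1)\rho}\otimes\St^*$, and it is nonzero and $B$-invariant. After scaling, this vector corresponds to $\id\in\St\otimes\St^*$ under Frobenius reciprocity. Apply $G\times^B-$, noting that $G\times^BZ_a'=X\times_{X'}Y_a'$, and take the product over $a$. We get a $G$-equivariant map
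\begin{align*}
\cO_{\widetilde{Y}}\to\bigl(\cO_{\widetilde{Y}'}\otimes_{\cO_{(X^r)'}}\cL\bigr)\otimes\V^*
\end{align*}
which is linear over both $\cO_{X^r}$ and $\cO_{\widetilde{Y}'}$, and which sends $1$ to the section $\id\in\V\otimes\V^*$.

PD envelopes commute with flat base change \cite[Section 3]{BO}, so $\cD=\cO_{\widetilde{Y}}\otimes_{\cO_{X^r}}\cD_X$. Tensoring the map above with $\cD_X$ over $\cO_{X^r}$ and then applying Proposition \ref{diagonal}, we obtain
\begin{align*}
\cD\to\cO_{Y'}\otimes_{\cO_{X'}}(\cD_X\otimes\cL)\otimes\V^*\to\cO_{Y'}\otimes\V\otimes\V^*=\cO_{Y'}\otimes\End(\St)^{\otimes r}.
\end{align*}
This map is equivariant and $\cO_{Y'}$-linear, and it sends $1$ to $\id^{\otimes r}$. Composing it with the multiplication $\End(\St)^{\otimes r}\to\End(\St)$ completes the proof. \qed

\section{The Vanishing Theorem}\label{vanishing}

We keep the notation of Section \ref{decomp}, and put $d:=\dim Y$.

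\begin{thm}\label{AN}
Let $\cM$ and $\Delta$ be as in Theorem \ref{main2}(2). For every dominant weight $\lambda$, we have
\begin{align*}
H^i_G\bigl(Y,\Omega^j\otimes\cM(\lfloor\Delta\rfloor)\otimes H^0(\lambda)\bigr)=0\qquad(i+j>d).
\end{align*}
\end{thm}

This implies Theorem \ref{main2}(2). Indeed, by Theorem \ref{good} we may replace $H^0(\lambda)$ with $k[G]$, which turns $H^i_G(Y,-)$ into ordinary sheaf cohomology. The case $j=d$ and the criterion of Theorem \ref{good} then give the good filtration.

\subsection{An equivariant form of Serre vanishing}

\begin{lem}\label{Serre}
Let $\Gamma$ be a closed $G$-stable subvariety of a power $X^N$ with $N\geq1$. Let $\cA$ be an ample $G$-linearized line bundle and $\cF$ an equivariant coherent sheaf on $\Gamma$. For each $i>0$, we have $H^i_G(\Gamma,\cF\otimes\cA^m)=0$ for all large $m$.
\end{lem}

\begin{proof}
Put $R:=\bigoplus_{m\geq0}H^0(\Gamma,\cA^m)$ and $M:=\bigoplus_{m\geq0}H^0(\Gamma,\cF\otimes\cA^m)$. By ordinary Serre vanishing, it suffices to show that $H^i(G,M)$ is finite dimensional. By the theorem of Touz\'e and van der Kallen \cite{TvdK}, it is a finitely generated module over the finitely generated algebra $R^G$. So it suffices to show that $H^i(G,M_f)=0$ for each homogeneous $f\in R^G$ of positive degree.

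The open set $\Gamma_f$ is affine. Let $S\to\Gamma_f$ be the pullback of the $T$-torsor $G/U\to X$ under the first projection. Then $S$ is an affine $G$-variety, and $M_f$ is a direct summand, as a $G$-module, of a $G$-equivariant $k[S]$-module. For $x\in X$, let $B_x$ be the stabilizer of $x$, with unipotent radical $U_x$ and $\mathfrak{n}_x:=\operatorname{Lie}U_x$. The stabilizer scheme of a point of $S$ over $(x_1,\dots,x_N)$ is
\begin{align*}
U_{x_1}\cap\bigcap_jB_{x_j}=\bigcap_jU_{x_j}.
\end{align*}
By Theorem \ref{goodp}(2), this scheme is isomorphic to the vector space $\bigcap_j\mathfrak{n}_{x_j}$. Hence all stabilizers are smooth, connected and unipotent.

A closed orbit is affine, so its stabilizer is reductive \cite{Ri}, and hence trivial. Every orbit has a closed orbit in its closure, so all orbits have dimension $\dim G$. Thus all stabilizer schemes are trivial. It follows that $S\to\operatorname{Spec}k[S]^G$ is a $G$-torsor \cite[Section 8]{BR}. Equivariant $k[S]$-modules therefore have no higher $G$-cohomology.
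\end{proof}

\subsection{Proof of Theorem \ref{AN}}
For $e\geq0$ and $q:=p^e$, set
\begin{align*}
\cN_e:=\cM^q(\lfloor q\Delta\rfloor),\qquad S_e:=H^0(q\lambda+(q-1)\rho)\otimes H^0((q-1)\rho^*).
\end{align*}
By Theorem \ref{St}, applied to $\rho$ and to $\rho^*$, we have $S_{e+1}\simeq S_e^{(1)}\otimes\End(\St)$. Fix $t>d$, and put
\begin{align*}
h_e:=\bigoplus_jH^{t-j}_G(Y,\Omega^j\otimes\cN_e\otimes S_e).
\end{align*}
We have to prove that $h_0=0$.

First, we show that $h_{e+1}=0$ implies $h_e=0$. We have $\cN_{e+1}=\cN_e^p(D)$, where the divisor $D:=\lfloor pq\Delta\rfloor-p\lfloor q\Delta\rfloor$ satisfies $0\leq D\leq(p-1)E$. For such a divisor, the inclusion $\Omega^\bullet\to\Omega^\bullet(D)$ is a quasi-isomorphism \cite[Lemma 3.3]{Ha}. By (\ref{inflation}) and Theorem \ref{main2}(1), the Frobenius twist of the vector space $h_e$ is therefore
\begin{align*}
H^t_{G'}\Bigl(Y',\bigoplus_j\Omega'^j[-j]\otimes\cN_e'\otimes S_e^{(1)}\Bigr)
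&\simeq H^t_G\Bigl(Y',\bigoplus_j\Omega'^j[-j]\otimes\cN_e'\otimes S_{e+1}\Bigr)\\
&\simeq H^t_G\bigl(Y',\Omega^\bullet(D)\otimes_{\cO_{Y'}}\cN_e'\otimes S_{e+1}\bigr).
\end{align*}
The second isomorphism uses that $\St$ is a tensor factor of $S_{e+1}$. The $j$-th term of the last complex is $\Omega^j\otimes\cN_{e+1}\otimes S_{e+1}$. Hence the last group vanishes if $h_{e+1}=0$.

Next, we show that $h_e=0$ for large $e$. The variety $\Gamma:=Y\times X\times X$ is a closed $G$-stable subvariety of a power of $X$. By the K\"unneth formula, the $j$-th summand of $h_e$ is $H_G^{t-j}(\Gamma,-)$ of the sheaf
\begin{align}\label{sheaf}
(\Omega^j\otimes\cN_e)\boxtimes\cL(q\lambda+(q-1)\rho)\boxtimes\cL((q-1)\rho^*).
\end{align}
Choose an integer $c>0$ such that $c\Delta$ is integral. The line bundle
\begin{align*}
\cA:=\cM^c(c\Delta)\boxtimes\cL(c\lambda+c\rho)\boxtimes\cL(c\rho^*)
\end{align*}
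is ample. The sheaf (\ref{sheaf}) is the tensor product of $\cA^{\lfloor q/c\rfloor}$ with a sheaf which depends only on $j$ and on $q$ modulo $c$. Since $t-j>0$, Lemma \ref{Serre} gives $h_e=0$ for large $e$. Descending induction now yields $h_0=0$. \qed

\section{Tensor Products of Demazure Modules}\label{mainsec}

From now on, we allow $p=0$ as well. We prove the following theorem.

\begin{thm}\label{triple}
For all $i>0$, all dominant weights $\lambda_a$, and all $w_a\in W$ shortest in $w_aW_{\lambda_a}$, we have
\begin{align*}
H^i\bigl(B,P_{w_1}(\lambda_1)\otimes Q_{w_2}(\lambda_2)\otimes Q_{w_3}(\lambda_3)\otimes k_{-\rho}\bigr)=0.
\end{align*}
\end{thm}

Combining this with Theorem \ref{criterion}(1) and (2), we obtain the tensor product theorem.

\begin{thm}\label{tensor}
Let $M$ and $N$ be finite dimensional $B$-modules, and assume that $M$ has a relative Schubert filtration.
\begin{enumerate}
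\item If $N$ has an excellent filtration, then so does $k_{-\rho}\otimes M\otimes N$.
\item If $N$ has a relative Schubert filtration, then so does $k_{-\rho}\otimes M\otimes N$.
\end{enumerate}
\end{thm}

By Theorem \ref{criterion}(3), we may take $M=P_v(\lambda)$ and $N=P_w(\mu)$ in (1). The dual statement is Theorem \ref{main1}. We look at an example before turning to the proof.

\subsection{An example}
We denote by $\kappa_{w\lambda}$ the character of $V_w(\lambda)$.

\begin{exm}
Let the root system be of type $A_2$, and write $(a,b)$ for $a\varpi_1+b\varpi_2$. The smallest product with a negative coefficient is
\begin{align*}
\kappa_{s_1(1,0)}\kappa_{s_2(0,1)}=\kappa_{s_1(1,1)}+\kappa_{s_2(1,1)}-\kappa_{(1,1)}+\kappa_{(0,0)}.
\end{align*}
So some twist is needed in Theorem \ref{main1}. Now take $\lambda=(2,0)$ and $\mu=(0,2)$. The weights of $k_\rho\otimes V_{s_1}(\lambda)\otimes V_{s_2}(\mu)$ are $(3,3)-a\alpha_1-b\alpha_2$ with $0\leq a,b\leq2$. Only $(-1,5)$ and $(5,-1)$ are not dominant, and we find
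\begin{align*}
e^\rho\kappa_{s_1\lambda}\kappa_{s_2\mu}=\kappa_{s_1(1,4)}+\kappa_{s_2(4,1)}+\kappa_{(3,3)}+\kappa_{(2,2)}+\kappa_{(3,0)}+\kappa_{(0,3)}+\kappa_{(1,1)}.
\end{align*}
This flag does not come from a decomposition of the crystal $b_\rho\otimes\mathcal{B}_{s_1}(\lambda)\otimes\mathcal{B}_{s_2}(\mu)$. In the conventions of \cite{Ko}, the $1$-string starting at $b_\rho\otimes b_\lambda\otimes\tilde{f}_2^2b_\mu$ has six elements, of which exactly four lie in this set. Thus the string property fails after the twist, as it does before.
\end{exm}

\subsection{Proof of Theorem \ref{triple}}
Take $r=3$, and let $Z_a$ be a Bott--Samelson resolution of $X_{w_a}$. Let $\pi_0:Y\to X$ be the bundle projection. For $a=1,2,3$, let $\pi_a:Y\to X$ be the map $[g,z_1,z_2,z_3]\mapsto g\theta(z_a)$. Set
\begin{align*}
\cM:=\bigotimes_{a=1}^3\pi_a^*\cL(\lambda_a+\rho),\qquad\cF:=\omega_Y(E_1)\otimes\cM.
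\end{align*}
The fiber of $\omega_X$ at $o$ has weight $\sum_{\alpha>0}\alpha$. After twisting the linearization of $\cM$ by a character of $G$ if necessary, (\ref{omega}) shows that the restriction of $\cF$ to $Z_1\times Z_2\times Z_3$ is
\begin{align*}
\bigl(\theta^*\cL(\lambda_1)\boxtimes\theta^*\cL(\lambda_2)(-\partial Z_2)\boxtimes\theta^*\cL(\lambda_3)(-\partial Z_3)\bigr)\otimes k_{2\rho-3\rho}.
\end{align*}
By (\ref{recip}) and (\ref{sections}), the group in the theorem is $H^i_G(Y,\cF)$.

By (\ref{Chev}), there is an effective divisor $D_a$ whose support is exactly $E_a$, and such that
\begin{align*}
\cO(D_a)\simeq\pi_0^*\cL(\rho)\otimes\pi_a^*\cL(-w_a^{-1}\rho).
\end{align*}
For a small rational number $\epsilon>0$, put $\Delta_0:=\epsilon(3D_1-D_2-D_3)$. Then $\cM(\Delta_0)$ is the pullback, under $(\pi_0,\pi_1,\pi_2,\pi_3):Y\to X^4$, of the $\mathbb{Q}$-line bundle with weights
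\begin{align*}
\epsilon\rho,\quad\lambda_1+\rho-3\epsilon w_1^{-1}\rho,\quad\lambda_2+\rho+\epsilon w_2^{-1}\rho,\quad\lambda_3+\rho+\epsilon w_3^{-1}\rho.
\end{align*}
This bundle on $X^4$ is ample. The boundary components generate $\operatorname{Pic}Z_a$, so some divisor $D$ supported on $E$ is ample relative to $\pi_0$, and hence relative to $Y\to X^4$. Therefore $\cM(\Delta)$ is ample for $\Delta:=\Delta_0+\epsilon'D$, where $\epsilon'>0$ is rational and sufficiently small compared with $\epsilon$.

The coefficients of $\Delta$ lie in $(0,1)$ along $E_1$, and in $(-1,0)$ along $E_2$ and $E_3$. Hence $E+\lfloor\Delta\rfloor=\lceil\Delta\rceil=E_1$, and
\begin{align*}
\cF=\Omega^d_Y(\log E)\otimes\cM(\lfloor\Delta\rfloor)=\omega_Y\otimes\cM(\lceil\Delta\rceil).
\end{align*}
If $p>0$, then $H^i_G(Y,\cF)=0$ for $i>0$ by Theorem \ref{AN}, with $j=d$ and $\lambda=0$. If $p=0$, the same vanishing follows from the Kawamata--Viehweg theorem and the complete reducibility of $G$-modules. \qed

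\section{Some Applications}\label{application}

\subsection{The key positivity problem}
For $G=GL_n$, the characters $\kappa_{w\lambda}$ are the key polynomials, and we may take $e^\rho=x_1^{n-1}x_2^{n-2}\cdots x_{n-1}$. The key positivity problem discussed in \cite{Ko} asks when $\kappa_{v\lambda}\kappa_{w\mu}$ is a nonnegative sum of Demazure characters. After the twist, no condition on $v$ and $w$ is needed.

\begin{cor}\label{many}
The tensor product of $m\geq1$ Demazure modules with $k_{(m-1)\rho}$ has a Demazure flag. In particular, $e^{(m-1)\rho}\kappa_{w_1\lambda_1}\cdots\kappa_{w_m\lambda_m}$ is a sum of Demazure characters.
\end{cor}

\begin{proof}
Apply Theorem \ref{main1} repeatedly.
\end{proof}

The statement about characters requires only the case $p=0$. A tensor product theorem for a different family of $B$-modules in type A, whose characters are the Schubert polynomials, is due to Watanabe \cite{Wa}.

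\subsection{Modules which preserve Demazure flags}

\begin{proof}[Proof of Theorem \ref{app1}]
If $k_\rho\otimes M^*$ has a relative Schubert filtration, then $M^*\otimes P_w(\mu)$ has an excellent filtration by Theorem \ref{tensor}(1).

Conversely, suppose that every $M^*\otimes P_w(\mu)$ has an excellent filtration. The divisor $\partial X_{w_\circ}$ is the zero scheme of a section of $\cL(\rho)$ of weight $\rho^*$. Hence $Q_{w_\circ}(\rho)=k_{\rho^*}$, which is $k_\rho$ up to a character of $G$. Theorem \ref{criterion}(1) gives
\begin{align*}
H^i(B,M^*\otimes P_w(\mu)\otimes k_\rho)=0\qquad(i>0).
\end{align*}
By Theorem \ref{criterion}(2), the module $k_\rho\otimes M^*$ has a relative Schubert filtration.
\end{proof}

Thus the hypothesis on $M$ in Theorem \ref{tensor}(1) cannot be weakened.

\subsection{Good filtrations of induced modules}

\begin{cor}\label{induced}
Let $M_1,\dots,M_r$, with $r\geq2$, be finite dimensional $B$-modules with excellent filtrations. Let $\lambda$ be a weight such that $\lambda-(r-2)\rho$ is dominant. Then the vector bundle on $X$ associated with $k_{-\lambda}\otimes M_1\otimes\cdots\otimes M_r$ has no higher cohomology, and its module of sections has a good filtration.
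\end{cor}

\begin{proof}
By Theorem \ref{PM} and Corollary \ref{many}, the module $k_{-\lambda}\otimes M_1\otimes\cdots\otimes M_{r-1}$ has an excellent filtration. Let $\mu$ be dominant. As above, $Q_{w_\circ}(\mu+\rho)=k_{\rho^*}\otimes H^0(\mu)$. So $M_r\otimes H^0(\mu)$ has an excellent filtration, by Theorem \ref{tensor}(1). Theorem \ref{criterion} now gives
\begin{align*}
H^i\bigl(B,k_{-\lambda}\otimes M_1\otimes\cdots\otimes M_r\otimes H^0(\mu)\bigr)=0\qquad(i>0).
\end{align*}
Both assertions follow from (\ref{recip}) and Theorem \ref{good}, as at the beginning of Section \ref{vanishing}.
\end{proof}

The dual Weyl modules of a standard Levi subgroup with antidominant lowest weights are among the modules $P_w(\lambda)$. So Corollary \ref{induced} applies, for example, to a tensor product of such modules for three different Levi subgroups, twisted by any ample line bundle.

\end{document}
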